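\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}

\title[Cumulants and droplets]{Cumulants and droplets:\\ the essential singularity of the Ising model at every subcritical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the pressure of the Ising model on $\Z^d$ has no analytic continuation through zero magnetic field, for every $d\geq 2$ and every temperature below the critical one. This singularity was predicted by Andreev, Fisher and Langer in the 1960s, and Isakov established it in 1984 at very low temperature. We also determine the sign and the growth of the Taylor coefficients: the $k$-th cumulant per site of the magnetization in the plus phase is $(-1)^k(k!)^{d/(d-1)}(A+o(1))^k$, where $A$ is the constant that the droplet theory derives from the Wulff crystal.

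The proof has a formal resemblance to mod-$\phi$ convergence. We divide the Laplace transform of the magnetization by a reference transform, which is controlled by dependency graphs and spanning trees. The residue is a positive mixture of nearly exponential functions, and the high cumulants can be read from it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cumulants at a first order phase transition}
Fix $d\geq2$ and an inverse temperature $\beta>\beta_c(d)$. For a cube $\Lambda\subset\Z^d$ and spins $\sigma_u=\pm1$, set $M_\Lambda=\sum_{u\in\Lambda}\sigma_u$. The pressure of the nearest neighbor Ising model is
$$\Psi(h)=\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\log\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\beta\sum_{u\sim v}\sigma_u\sigma_v+hM_\Lambda\Big).$$
It is analytic for $h\neq0$ by the Lee--Yang theorem, and $\Psi'(0+)=m^*>0$ is the spontaneous magnetization. All the right derivatives $\Psi^{(k)}(0+)$ exist. They are the cumulants per site of $M_\Lambda$ under the plus state $\mu^+$ at zero field (Lemma \ref{lem:poly}).

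In mean field theory, the branch $h>0$ continues analytically to negative fields, where it describes a metastable phase. Andreev \cite{And64}, Fisher \cite{Fis67} and Langer \cite{Lan67} predicted that droplets forbid such a continuation for short range interactions. To state their prediction, set
$$\alpha=\frac d{d-1},\qquad w=\inf_{\mathrm{vol}(W)=1}\int_{\partial W}\tau_\beta(\mathbf n)\in(0,\infty),$$
where the surface tension $\tau_\beta$ includes the factor $\beta$. Thus $w$ is the energy of the Wulff crystal of unit volume. A droplet of the minus phase with volume $V$ has probability about $\exp(-wV^{1/\alpha})$, and it lowers the magnetization by $2m^*V$. If droplets formed a Poisson process, the $k$-th cumulant would be
$$\sum_V(-2m^*V)^k\exp(-wV^{1/\alpha});$$
see also \cite{GNW80}. In the true model, however, a cumulant is an alternating sum of products of moments, and one has to rule out cancellations.

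\subsection{Main results}
We show that the prediction is correct in the whole coexistence region.

\begin{theorem}\label{thm:main}
For every $d\geq2$ and every $\beta>\beta_c(d)$, as $k\to\infty$,
$$\Psi^{(k)}(0+)=(-1)^k\,(k!)^{\alpha}\,\Big(2m^*\big(\alpha/w\big)^{\alpha}+o(1)\Big)^k.$$
\end{theorem}

\begin{corollary}\label{cor:main}
For every $d\geq2$ and every $\beta>\beta_c(d)$, no function holomorphic near $0$ agrees with $\Psi$ on an interval $(0,\eps)$. Likewise, the isotherm $m\mapsto h(m)$, defined for $m>m^*$, has no analytic continuation through $m^*$.
\end{corollary}

Indeed, the Taylor series has radius of convergence zero since $\alpha>1$. The second assertion follows by inverting $\Psi'$, because $\Psi''(0+)\geq1-(m^*)^2>0$.

\begin{remark}
The closest earlier result is due to Isakov \cite{Isa84}. For $\beta$ sufficiently large, he showed that $|\Psi^{(k)}(0+)|$ lies between $C_-^k(k!)^\alpha$ and $C_+^k(k!)^\alpha$ for large $k$. Friedli and Pfister \cite{FP04} proved non-analyticity for general two-phase Pirogov--Sinai models, again at very low temperature. Kunz and Souillard \cite{KS78} treated percolation, where the relevant series has positive terms. To our knowledge, Theorem \ref{thm:main} is new in two respects:
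\begin{itemize}
\item it holds up to the critical point, far outside the domain of convergence of the contour expansion;
\item it identifies the exponential constant, which was not known even at low temperature.
\end{itemize}
\end{remark}

\subsection{Residues and dependency graphs}
F\'eray, M\'eliot and Nikeghbali \cite{FMN13} write a Laplace transform as a reference transform times a residue, and they extract precise asymptotics from the residue by tilting. They control the logarithm of such a transform by counting spanning trees in a dependency graph. Our argument has similar features, and it takes their link between cumulants and deviations in the opposite direction, in order to go from large deviations to cumulants.
\begin{itemize}
\item Section \ref{sec:coding} realizes $\mu^+$ as a function of independent variables. All long range dependence is carried by the components of a sparse percolation, which we call \emph{defects}.
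\item The reference transform is obtained by ignoring the droplets carried by defects of size larger than $\delta k$. In Section \ref{sec:ref}, tree bounds show that it has no zero in a disk whose radius is a large multiple of $k^{1-\alpha}$. This remains true after conditioning on the large defects.
\item Hence the residue is a positive mixture of functions close to exponentials, whose $k$-th coefficients are positive or negligible (Section \ref{sec:proof}). The Wulff theorem gives their total (Section \ref{sec:wulff}). The nonlinear terms of the logarithm are exponentially smaller, because two droplets cost more than one.
\end{itemize}

\begin{remark}
Several ingredients are borrowed. The saddle point treatment of each large droplet is Isakov's. Combining coupling from the past with a cluster expansion is an idea of Ott \cite{Ott20}; see \cite{HS22} for codings of the random-cluster model, and \cite{DG26} for analyticity in $\beta$. Lemma \ref{lem:good} uses the censoring argument of \cite{PW13}. The exploration of Section \ref{sec:explore} is modeled on Beck's treatment of the local lemma \cite{Bec91}.
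\end{remark}

\subsection{Discussion on the hypotheses}
The results are unconditional. Besides classical facts found in \cite{FV17,Gri06}, the information that we need on the Ising model is gathered in Theorem \ref{thm:inputs}. We do not obtain the subexponential corrections predicted in \cite{Lan67,GNW80}.

Distances are taken in the supremum norm, and $A^{+j}$ is the set of points at distance at most $j$ from $A$. We write $B_n(u)=\{u\}^{+n}$, and $[z^k]f$ for a Taylor coefficient at $0$. The constants $c,C>0$ may change from line to line. They depend on $d$, $\beta$ and the parameters already fixed, but never on $k$ or $\Lambda$.

\section{Preliminaries}

\subsection{The low temperature phase}
Let $\phi$ be the random-cluster measure on $\Z^d$ with parameters $1-\e^{-2\beta}$ and $2$, and let $\phi^1_\Delta$, $\phi^0_\Delta$ be its wired and free versions in a box $\Delta$. One obtains $\mu^+$ by giving the spin $+$ to the unique infinite cluster, and independent uniform spins to the finite clusters. The same rule turns $\phi^1$ into the measure $\mu^+_\Lambda$ with plus boundary conditions.

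For $L\geq1$ and $x\in\Z^d$, consider the block $Q_x=Lx+[0,L)^d$ and the box $Q_x^j=\bigcup_{|x'-x|\leq j}Q_{x'}$. We call $x$ \emph{regular} for a configuration $\omega$ if the restriction of $\omega$ to $Q^2_x$ has exactly one cluster of diameter at least $L$, and if this cluster meets the $5^d$ blocks of $Q_x^2$. We call it the \emph{giant} of $x$. If a vertex of $Q_x^1$ has a cluster of diameter at least $L$ in $\omega$, then it lies in this giant. In particular, the giants of two regular points at distance $1$ intersect.

\begin{theorem}\label{thm:inputs}
For $d\geq2$ and $\beta>\beta_c$, the following statements hold.
\begin{enumerate}
\item If $A$ depends on the edges of $B_n(0)$ and $A'$ on the edges that are not in $B_{2n}(0)$, then
$|\phi[A\cap A']-\phi[A]\phi[A']|\leq C\e^{-cn}\phi[A]\phi[A']$.
\item Under $\mu^+$, one has $0\leq\mathrm{Cov}(\sigma_u,\sigma_v)\leq C\e^{-c|u-v|}$.
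\item As $L\to\infty$, $\phi[x\text{ is regular}]\to1$.
\item There is $v_0>0$ such that, for $0<v<v_0$ and cubes $\Lambda$ of side $n\to\infty$,
$$n^{1-d}\log\mu^+_\Lambda\big[M_\Lambda\leq m^*(1-2v)|\Lambda|\big]\to-wv^{1/\alpha}.$$
\end{enumerate}
\end{theorem}

For $d\geq3$, items (1) and (2) are proved in \cite{DGR20}. Item (3) is in \cite{Pis96} and item (4) in \cite{CP00}, under assumptions that were verified for all $\beta>\beta_c$ in \cite{Bod05,Bod06}. For $d=2$, see respectively \cite{Ale98}, \cite{CCS87}, \cite{CM04} and \cite{Iof94,Iof95}.

Taking for $A'$ the event that the edges around $B_{2n}(0)$ are all open, or all closed, we see that $\phi^1_{B_{2n}(0)}$, $\phi^0_{B_{2n}(0)}$ and $\phi$ agree on $B_n(0)$ up to factors $1+O(\e^{-cn})$. Also, since $\Psi'(0+)=m^*$, Chernoff's inequality gives for large cubes, under $\mu^+$ as well as $\mu_\Lambda^+$,
\begin{equation}\label{eq:excess}
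\PP[M_\Lambda\geq(m^*+\eps)|\Lambda|]\leq\e^{-c(\eps)|\Lambda|}.
\end{equation}
We set $\gamma=w\,(m^*)^{-1/\alpha}$. By item (4), an excess of $N$ minus spins has probability about $\exp(-\gamma N^{1/\alpha})$.

A set is \emph{$j$-connected} if it is connected by steps of length at most $j$. For $A\subset\Z^d$, let $\partial A=A^{+1}\setminus A$. We shall use the following fact \cite{Tim13}: if $A$ is finite and $1$-connected, and if $O$ is a nearest neighbor component of $\Z^d\setminus A$, then $O\cap\partial A$ is $1$-connected.

\subsection{Cumulants in a cube}
The next lemma is a quantitative form of an argument of Lebowitz \cite{Leb72}.

\begin{lemma}\label{lem:poly}
The pressure is smooth on $[0,\infty)$. For every large $k$, there is a polynomial $P_k$ of degree at most $d$, whose coefficient of degree $d$ is $\Psi^{(k)}(0+)$, such that under $\mu^+$
$$|\kappa^{(k)}(M_\Lambda)-P_k(\ell)|\leq1\quad\text{for all cubes $\Lambda$ of side }\ell\geq k^3.$$
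\end{lemma}

\begin{proof}
Tilt $\mu^+$ by $\e^{hM_\Lambda}$, with $h\geq0$. By the GHS inequality, Theorem \ref{thm:inputs}(2) still holds. The functions $\sum_{u\in A}\sigma_u\pm\prod_{u\in A}\sigma_u$ are increasing, so the FKG inequality gives
$$\Big|\mathrm{Cov}\Big(\prod_{u\in A}\sigma_u,\prod_{v\in A'}\sigma_v\Big)\Big|\leq\sum_{u\in A,\,v\in A'}\mathrm{Cov}(\sigma_u,\sigma_v).$$
A list of $k$ points of diameter $D>0$ splits into two groups at distance at least $D/k$. In the moment-cumulant formula, factorizing each moment along these groups yields $0$. Hence
$$|\kappa(\sigma_{u_1},\ldots,\sigma_{u_k})|\leq (2k)^{Ck}\,\e^{-cD/k}.$$
Each derivative of $|\Lambda|^{-1}\log\mu^+[\e^{hM_\Lambda}]$ is therefore bounded on $[0,\infty)$, uniformly in $\Lambda$. By the Arzel\`a--Ascoli theorem, $\Psi$ is smooth there and the derivatives converge.

At $h=0$, translation invariance gives
$$\kappa^{(k)}(M_\Lambda)=\sum_{u_1=0,\,u_2,\ldots,u_k}\kappa(\sigma_{u_1},\ldots,\sigma_{u_k})\prod_{i=1}^d(\ell-D_i)_+,$$
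where $D_i$ is the width of the list in direction $i$. Define $P_k$ by dropping the positive parts. The error is at most $(2k)^{Ck}\sum_{D\geq\ell}D^{Ck}\e^{-cD/k}\leq1$.
\end{proof}

\subsection{Sums over trees}
Give summable complex weights $W(P)$ to the finite non-empty sets $P\subset\Z^{d+1}$. Let $Z$ be the sum of $\prod W(P)$ over the finite families of disjoint sets. Formally,
\begin{equation}\label{eq:log}
\log Z=\sum_{n\geq1}\frac{(-1)^{n-1}}{n!}\sum_{P_1,\ldots,P_n}\mathrm F_H\,W(P_1)\cdots W(P_n).
\end{equation}
Here $H$ is the intersection graph of the $P_i$, and $\mathrm F_H$ is the functional of \cite[Section 9.3]{FMN13}, which lies between $0$ and the number of spanning trees of $H$. Summing over the trees gives the classical criterion below.

\begin{lemma}[\cite{KP86,Uel04}]\label{lem:KP}
Suppose that $\sum_{P\ni y}|W(P)|\e^{\lambda|P|}\leq\lambda$ for all $y$. Then \eqref{eq:log} converges absolutely to a logarithm of $Z$. For each $y$, the terms with $y\in P_1\cup\cdots\cup P_n$ have total modulus at most $\lambda$.
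\end{lemma}

We need a second tree bound. Consider countably many objects $o$, each with a finite \emph{region} $\overline o\subset\Z^{d+1}$. Let $\cK$ be a random set of objects such that $\PP[o_1,\ldots,o_n\in\cK]\leq\prod_i\pi(o_i)$ for distinct $o_i$. For a finite set $S_0$, let $\cK(S_0)$ be the set of objects joined to $S_0$ by a chain of objects of $\cK$ with overlapping regions.

\begin{lemma}\label{lem:tree}
If $m(o)\geq0$ and $\sum_{\overline o\ni y}\pi(o)(\e^{m(o)+\lambda|\overline o|}-1)\leq\lambda$ for all $y$, then
$$\EE\exp\Big(\sum_{o\in\cK(S_0)}m(o)\Big)\leq\e^{\lambda|S_0|}.$$
\end{lemma}

\begin{proof}
Expand the exponential as the sum of $\prod(\e^{m(o)}-1)$ over the finite sets of marked objects of $\cK(S_0)$. Each such set extends to a forest of distinct objects of $\cK$ in which the roots meet $S_0$, each child overlaps its parent, and every leaf is marked.

Give the weight $\pi(o)$ to each object and the extra weight $\e^{m(o)}-1$ to each mark. The total weight $t_n(o)$ of such trees with root $o$ and at most $n$ generations satisfies $t_0=0$ and
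$$t_n(o)\leq\pi(o)\Big(\e^{m(o)}\prod_{\overline{o'}\cap\overline o\neq\emptyset}(1+t_{n-1}(o'))-1\Big).$$
By induction, $\sum_{\overline o\ni y}t_n(o)\leq\lambda$. The forests thus have total weight at most $\e^{\lambda|S_0|}$.
\end{proof}

\subsection{A mod-Poisson estimate}
The following lemma resembles the local estimate of \cite[Section 3.2]{FMN13}, with a residue that may be exponentially large.

\begin{lemma}\label{lem:saddle}
There are absolute constants $\eps_0,n_0>0$ with the following property. Let $n\geq n_0$, $\nu>0$ and $\eps\leq\eps_0$. Let $E$ be holomorphic for $|z|<3n/\nu$ and real on the real axis, with $|E(z)|\leq\eps\nu|z|$. Then
$$[z^n]\,\e^{\nu z+E(z)}=(\e\nu/n)^n\,\e^{O(\eps n+\log n)}>0.$$
\end{lemma}

\begin{proof}
The function $G(\zeta)=E(n\zeta/\nu)/n$ and its first three derivatives are $O(\eps)$ for $|\zeta|\leq2$. So there is a real $\rho=1+O(\eps)$ with $\rho(1+G'(\rho))=1$. The coefficient equals
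$$\Big(\frac\nu{n\rho}\Big)^n\frac1{2\pi}\int_{-\pi}^\pi\e^{n\Phi(u)}\,du,\qquad\Phi(u)=\rho\e^{\I u}+G(\rho\e^{\I u})-\I u.$$
Here $\Phi(0)=1+O(\eps)$ and $\Phi''(0)=-1+O(\eps)$ are real, $\Phi'(0)=0$, and $\Phi'''=O(1)$. Since $\mathrm{Re}\,G(\rho\e^{\I u})$ is even,
$$\mathrm{Re}\,\Phi(u)-\Phi(0)\leq-\rho(1-\cos u)+O(\eps u^2)\leq-u^2/10.$$
By Laplace's method, the integral is $(1+o(1))\,\e^{n\Phi(0)}\sqrt{2\pi/(n|\Phi''(0)|)}$, uniformly as $n\to\infty$.
\end{proof}

\section{A dependency structure for the plus phase}\label{sec:coding}

\subsection{Block updates}
We call the points $y=(x,j)\in\Z^d\times\Z$ \emph{sites}. We order them by the time $j$, and then lexicographically by $x$. We identify $x\in\Z^d$ with the site $(x,0)$. Let $\Delta_y=\Delta_x$ be the set of edges with both ends in $Q_x^1$.

The sites carry i.i.d.\ variables $U_y$. Each consists of one uniform variable for each edge of $\Delta_x$ and one uniform sign for each vertex of $Q_x$. The \emph{update} at $y$ resamples $\Delta_y$ from the random-cluster measure with the wiring induced by the other edges. It does so edge by edge, using the uniform variables. This map is increasing, it depends on its input only through the wiring, and it preserves $\phi$.

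Given a finite set $W$ of sites, we define an upper and a lower process, in which each site $y$ has an output in $\{0,1\}^{\Delta_y}$. The \emph{state before $y$} gives to each edge $e$ the value output by the last site $y'<y$ with $e\in\Delta_{y'}$.
\begin{itemize}
\item If $y\in W$, its output is the result of the update at $y$ applied to this state.
\item If $y\notin W$, its output is all open in the upper process, and all closed in the lower one.
\end{itemize}
When $W$ grows, the upper process decreases and the lower one increases, and they remain ordered. Their states are stochastically above and below $\phi$, respectively. We write $\omega^{W,\pm}$ for the states after all the sites of negative time.

\begin{definition}
A site $y=(x,j)$ is \emph{good} if the following holds for $W=\{y\}^{+4}$. Before every site of time $j$, the upper and lower states agree on the edges of $Q_x^2$, and $x$ is regular for them. Otherwise $y$ is \emph{bad}.
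\end{definition}

This event depends only on the variables in $\{y\}^{+4}$. If $y$ is good, the agreement persists for larger $W$. The two outputs of $y$ then coincide, as one sees from the state before the successor of $y$.

\begin{lemma}\label{lem:good}
As $L\to\infty$, $\PP[y\text{ is bad}]\to0$.
\end{lemma}

\begin{proof}
Let $|x'-x|\leq2$ and $\Delta=\Delta_{x'}$. Extend $\phi^1_\Delta$ by opening all the other edges. Just after the update at $(x',j-1)$, the upper state is dominated by $\phi^1_\Delta$. We claim that this remains true until the end of time $j$.

The sites outside $W$ do not affect $\Delta$ during this period. Consider an update in a box $\Delta'$, with kernel $T$. Let $\pi$ be the random-cluster measure on $\Delta\cup\Delta'$ with all the other edges open. The measure $\phi^1_\Delta$ has an increasing density $f$ with respect to $\pi$, and $T$ is a conditional expectation under $\pi$. For increasing $g$, the conditional FKG inequality gives
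$$\pi[f\,Tg]=\pi[Tf\,Tg]\leq\pi[fg].$$
Since $T$ is monotone, the claim follows. In the same way, the lower state dominates $\phi^0_\Delta$.

By Theorem \ref{thm:inputs}(1), at any given instant of time $j$, the two states therefore differ on $Q_x^2$ with probability $O(L^d\e^{-cL})$. As they are stochastically above and below $\phi$, their laws on $Q_x^2$ are also at total variation distance $O(L^d\e^{-cL})$ from $\phi$. Only $7^d+1$ instants have to be considered, and we conclude with Theorem \ref{thm:inputs}(3).
\end{proof}

\subsection{Defects}
A \emph{defect} is a $4$-connected component of the set of bad sites. For a finite $4$-connected set $K$, let $\widehat K$ be the union of $K$ and of the finite nearest neighbor components of $\Z^d\setminus K$, taken in the slice of time $0$. By the isoperimetric inequality, there is $c_0=c_0(d)\leq19^{-d-1}$ such that
$$c_0\,|\widehat K^{+8}|\leq|K|^\alpha.$$
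For $p>0$, set $p'=2^{9^{d+1}}\sqrt p$ and $\theta=(p')^{9^{-d-1}}$. Consider, under a product measure, events $E_y$ that depend on $\{y\}^{+4}$ and have probability at most $p'$. Any $n$ of them occur together with probability at most $\theta^n$, by independence within each residue class modulo $9$.

The number of $4$-connected sets $K$ of size $n$ with $y\in\widehat K^{+8}$ is at most $C(d)^n$. We can thus fix $p=p(d)$ so small that
\begin{equation}\label{eq:peierls}
\sum_{K\,:\,y\in\widehat K^{+8}}\theta^{|K|/2}\,\e^{10|K|}\,|\widehat K^{+8}|\leq\frac{c_0}{100}.
\end{equation}
We then fix $L$, once and for all, so that $\PP[y\text{ is bad}]\leq p$. All the defects are almost surely finite.

\begin{proposition}\label{prop:coding}
Suppose that $W$ contains $\{(x,0)\}^{+8}$, and also $K^{+8}$ if $(x,0)$ lies in a defect $K$. Then $\omega^{W,+}=\omega^{W,-}$ on the edges with an end in $Q_x$. Consequently, $\omega=\lim_W\omega^{W,\pm}$ exists and has law $\phi$.
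\end{proposition}

\begin{proof}
If $(x,0)$ is good, this follows from the definition. Otherwise, each of these edges was last written by a site at distance at most $1$ from $(x,0)$, and that site is either good or in $K$. So it suffices to show that the two outputs agree at every site of $K$. We argue by induction along the order.

Let $y=(x_0,j)\in K$. Let $A$ be the $1$-connected component of $x_0$ in
$$B_3(x_0)\cup\{x':(x',j)\text{ is bad}\}.$$
The bad sites of $A\times\{j\}$ belong to $K$, and the sites of $\partial A\times\{j\}$ are good. All these sites lie in $K^{+4}$. By the induction hypothesis, the two states before $y$ agree on the edges with an end in $Q_A=\bigcup_{x'\in A}Q_{x'}$. They also agree on $Q^2_{x'}$ for $x'\in\partial A$, and these $x'$ are regular.

Take a path that joins two vertices of $Q^1_{x_0}$, avoids $\Delta_y$, and is open in the upper state. Consider one of its excursions outside $Q_A$. It starts and ends in blocks $x',x''\in\partial A$ that lie in the same component $O$ of $\Z^d\setminus A$. If it stays in $Q^2_{x'}$, it is open in the lower state. If not, its ends lie in the giants of $x'$ and $x''$. These are joined in the lower state through the giants of the $1$-connected set $O\cap\partial A$, which avoid $Q^1_{x_0}$.

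The two states thus induce the same wiring on $\Delta_y$, and the outputs agree.
\end{proof}

\subsection{Charges}
Give to each finite cluster $\cC$ of $\omega$ the sign attached at time $0$ to its smallest vertex. This realizes $\mu^+$, and the construction commutes with the translations by $L\Z^d$.

Let $\cC$ be a finite cluster of diameter at least $L$, and let $D$ be the set of blocks that it meets. No $x\in\partial D$ is regular, since otherwise $\cC$ would contain its giant and would meet $Q_x$. So the exterior part of $\partial D$ is a $1$-connected set of bad sites. It lies in a single defect $K(\cC)$, and $D\subset\widehat{K(\cC)}$.

Fix a cube $\Lambda$, and let $X$ be the number of minus spins in $\Lambda$. The \emph{charge} of $\cC$ is $|\cC\cap\Lambda|$ if its sign is minus, and $0$ otherwise. We define:
\begin{itemize}
\item $\xi_x\leq(3L)^d$, the total charge of the clusters of diameter less than $L$ whose smallest vertex is in $Q_x$;
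\item $q(K)\leq L^d|\widehat K|$, the total charge of the clusters with $K(\cC)=K$.
\end{itemize}
Then $X=\sum_x\xi_x+\sum_Kq(K)$, and our reference variables are
$$X_b=\sum_x\xi_x+\sum_{|K|\leq b}q(K),\qquad b\geq1.$$

\section{The reference Laplace transform}\label{sec:ref}

\subsection{A zero-free disk that survives conditioning}
Let $\eta$ consist of a finite set $S$ of sites and of values for the variables $U_S$. We write $\PP^\eta$ for the product measure in which these variables are frozen. A site is \emph{exposed} if it is bad with $\PP^\eta$-probability larger than $\sqrt p$.

\begin{definition}
We call $\eta$ \emph{closed} if:
\begin{enumerate}
\item[(a)] $\{y\}^{+8}\subset S$ for every exposed site $y$;
\item[(b)] $\widehat K^{+8}\subset S$ for every $4$-connected component $K$ of exposed sites.
\end{enumerate}
\end{definition}

Under (a), an exposed site is surely bad, and any site within distance $4$ of it is either exposed or surely good. So the exposed sites form entire defects. We call the other defects \emph{free}. Under (a) and (b), Proposition \ref{prop:coding} shows that $\eta$ determines $q(K)$ for every exposed defect. We denote by $N_b(\eta)$ the total charge of the exposed defects of size at most $b$. The total charge of all the exposed defects is at most $L^d|S|$.

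\begin{proposition}\label{prop:zero}
There is $c_1>0$ such that, with $r_b=c_1b^{1-\alpha}$, the following holds for $b\geq1$, $|z|\leq r_b$ and closed $\eta$. One has
$$\EE[\e^{zX_b}]=\e^{F_b(z)},\qquad\EE^\eta[\e^{zX_b}]=\e^{F_b(z)+zN_b(\eta)+G^\eta_b(z)},$$
where $F_b$ and $G_b^\eta$ are holomorphic, $|F_b(z)|\leq C|z||\Lambda|$ and $|G_b^\eta(z)|\leq C|z||S|$. Moreover, for $1\leq b_0\leq b$,
$$|F_b(z)-F_{b_0}(z)|\leq C\e^{-b_0}|z||\Lambda|,\qquad|G^\eta_b(z)-G^\eta_{b_0}(z)|\leq C\e^{-b_0}|z||S|.$$
\end{proposition}

\begin{proof}
Let $|t|\leq\e^{b_0}$. We introduce variables $Y_i$ with bases $D_i$, of two kinds.
\begin{itemize}
\item For $x\in\Z^d$, set $Y_x=\e^{z\xi_x}-1$ and $D_x=B_1(x)\times\{0\}$.
\item For a $4$-connected set $K$ of size at most $b$, set $Y_K=\e^{zq(K)}-1$ if $K$ is a free defect, and $Y_K=0$ otherwise. Multiply $Y_K$ by $t$ if $|K|>b_0$. Set $D_K=\widehat K$.
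\end{itemize}
Only finitely many of these variables can be non-zero, and their bases contain a block that meets $\Lambda$. The quantity $Z^\eta=\EE^\eta\prod_i(1+Y_i)$ equals $\EE^\eta[\e^{z(X_b-N_b)}]$ for $t=1$, and the same expression with $b_0$ for $t=0$.

Let $S_i$ be the $8$-neighborhood of the union of $D_i$ and of the free defects that meet $D_i$. By Proposition \ref{prop:coding}, for each set $S'$, the variable $Y_i\mathbf 1_{S_i=S'}$ depends only on $\eta$ and $U_{S'}$. The intersection graph of the sets $S'$ is thus a dependency graph for these variables. Expanding the product and factorizing over components, we write $Z^\eta$ as in Lemma \ref{lem:KP}, with
$$W(P)=\sum_{I\neq\emptyset}\EE^\eta\Big[\prod_{i\in I}Y_i\,;\ (S_i)_{i\in I}\text{ has a connected intersection graph and union }P\Big].$$

We check the hypothesis of that lemma with $\lambda=C_0L^d|z|$, where $C_0=C_0(d)$ is large. We take $c_1=c_0/(C_0L^d)$, so that $\lambda\leq c_0b^{1-\alpha}$. Consider the random set $\cK$ made of the following objects.
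\begin{itemize}
\item Each $x\in\Z^d$ belongs to $\cK$ independently of everything else, with probability $\pi(x)=\e^{(3L)^d|z|}-1\geq|Y_x|$. Its region is $\overline x=\{(x,0)\}^{+9}$, and we set $\e^{m(x)}=2\e^{\lambda|\overline x|}$.
\item The free defects belong to $\cK$, with $\pi(K)=\theta^{|K|}$ and with regions
\begin{equation}\label{eq:region}
\overline K=\widehat K^{+8}\ \text{ if }|K|\leq b,\qquad\overline K=K^{+8}\ \text{ otherwise}.
\end{equation}
We set $\e^{m(K)}=\big(1+\e^{|K|}(\e^{\lambda|\overline K|}-1)\big)\,\e^{\lambda|\overline K|}$, which is at least $(1+|Y_K|)\,\e^{\lambda|\overline K|}$.
\end{itemize}
Suppose that $I$ contributes to a set $P\ni y$, and that its indices of the first kind belong to $\cK$. Then $I\subset\cK(\{y\})$, and $P$ is covered by the regions of $\cK(\{y\})$. Summing over the non-empty subsets $I$ of $\cK(\{y\})$, we obtain
$$\sum_{P\ni y}|W(P)|\e^{\lambda|P|}\leq\EE^\eta\exp\Big(\sum_{o\in\cK(\{y\})}m(o)\Big)-1.$$

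We apply Lemma \ref{lem:tree} with parameter $\lambda/2$. Since $\lambda|\overline x|\leq1$, the objects $x$ contribute at most $2\e^2\,19^d\pi(x)\leq\lambda/4$ to its hypothesis if $C_0$ is large. Since $\lambda|\overline K|\leq|K|$, we have
$$\e^{m(K)+\lambda|\overline K|}-1\leq\e^{|K|}(\e^{3\lambda|\overline K|}-1)\leq3\lambda|\overline K|\e^{4|K|}.$$
By \eqref{eq:peierls}, the defects also contribute at most $\lambda/4$. Hence
$\sum_{P\ni y}|W(P)|\e^{\lambda|P|}\leq\e^{\lambda/2}-1\leq\lambda$.

Lemma \ref{lem:KP} now provides a logarithm of $Z^\eta$, holomorphic in $(z,t)$, with $|\log Z^\emptyset|\leq\lambda|\Lambda|$. If $P\cap S=\emptyset$, then $W(P)$ is the same as without conditioning. Therefore $|\log Z^\eta-\log Z^\emptyset|\leq2\lambda|S|$. Taking $t=1$ gives the first two bounds. Schwarz's lemma in the variable $t$ gives the last two.
\end{proof}

\subsection{Exploration of a closed set}\label{sec:explore}
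Start from a finite set $S=S_0$, and reveal $U_S$. As long as (a) fails, add $\{y\}^{+8}$ to $S$ for all the exposed sites $y$, and reveal the new variables. When (a) holds but (b) fails, add all the sets $\widehat K^{+8}$ required by (b), and start again. The procedure looks only at revealed variables. So, conditionally on its closed output $\eta$, the law of $U$ is $\PP^\eta$.

\begin{lemma}\label{lem:explore}
For $n\geq1$, the final set satisfies $\PP[|S|\geq n]\leq\exp(2c_0|S_0|-c_0n^{1/\alpha})$.
\end{lemma}

\begin{proof}
Call $y$ \emph{dangerous} if $\PP[y\text{ is bad}\mid U_J]>\sqrt p$ for some $J\subset\{y\}^{+4}$. This event depends on $\{y\}^{+4}$, and it has probability at most $p'$ by Markov's inequality. Let $\cK$ be the set of $4$-connected components of dangerous sites. Take $b=n^{1/\alpha}$ and $\lambda=c_0b^{1-\alpha}$, use the regions \eqref{eq:region}, and set
$$m(K)=\lambda|\overline K|+|K|\,\mathbf 1_{|K|>b}.$$
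Since $\lambda|K|\geq c_0$ for $|K|>b$, one has in all cases $\e^{m(K)+\lambda|\overline K|}-1\leq\lambda c_0^{-1}|\overline K|\e^{3|K|}$. So Lemma \ref{lem:tree} applies, by \eqref{eq:peierls}.

A site that is exposed at some stage is dangerous, and it lies within distance $4$ of the current set. Consequently, either $\cK(S_0)$ has a member of size larger than $b$, or $S$ is covered by $S_0$ and the regions of $\cK(S_0)$. If $|S|\geq n$, then in both cases $\sum_{K\in\cK(S_0)}m(K)\geq c_0b-\lambda|S_0|$. Markov's inequality concludes the proof.
\end{proof}

\section{Deviations of the total volume of droplets}\label{sec:wulff}

The Wulff theorem concerns a single box whose size is comparable to that of the droplet. We need its upper bound for droplets that may be elongated or far apart.

\begin{proposition}\label{prop:wulff}
Fix $t,C_1>0$, and let $F$ be a set of at most $k^{C_1}$ sites. Let $V$ be the union of the minus clusters $\cC$ such that $K(\cC)$ meets $F$ and has more than $\sqrt k$ sites. Uniformly in $F$,
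$$\PP[|V|\geq tk^\alpha]\leq\exp(-\gamma t^{1/\alpha}k+o(k)).$$
\end{proposition}

\begin{proof}
\emph{Step 1: concentration in a few cubes.} Let $\Sigma$ be the total size of the defects that meet $F$ and have more than $\sqrt k$ sites. By \eqref{eq:peierls},
$$\EE[\e^\Sigma]\leq\prod_K\big(1+(\e\theta)^{|K|}\big)\leq\exp(|F|\e^{-\sqrt k})\leq2.$$
We may therefore assume that $\Sigma\leq\gamma t^{1/\alpha}k$. Then $V$ lies in the union $G$ of the blocks of the corresponding sets $\widehat K$. This set has at most $Ck$ boundary edges, so $|G|\leq Ck^\alpha$. Moreover, $V$ consists of at most $Ck$ clusters, since each of them meets a block adjacent to its defect.

Fix a small $\eps>0$, and tile $\Z^d$ by cubes $B$ of side $n=\lceil k^{1/(d-1)}\rceil$. If $|G\cap B|\leq\eps n^d$, the relative isoperimetric inequality bounds $|G\cap B|$ by $C\eps^{1/d}n$ times the number of boundary edges of $G$ inside $B$. These cubes contain in total at most $C\eps^{1/d}k^\alpha$ points of $V$. There are at most $J=C/\eps$ other cubes, and the number of their possible positions is polynomial in $k$.

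\emph{Step 2: separation.} Let $D$ be an integer, large in terms of $\eps$. Cover the remaining cubes by at most $J$ boxes $B_\rho(u_i)$, with $\rho=n$. Whenever two of the boxes $B_{3D\rho}(u_i)$ meet, discard one of the two centers and multiply $\rho$ by $6D+1$. We end with a cover for which the boxes $B_{3D\rho}(u_i)$ are disjoint. Write $D\rho=D'n$, where $D'\geq D$ takes boundedly many values.

For some radius $r\in[\rho,D\rho-1]$, the spheres of radius $r$ around the $u_i$ contain at most $Ck/D'$ points of $V$. Close the open edges that go outwards from these points, and keep the spins. Given the spins, the edges between equal spins are independent Bernoulli variables, so each closure costs a constant factor. The closed edges are chosen among at most $CJ(D')^{d-1}k$ edges. Hence the operation costs a factor at most
$$\exp\big(Ck\log(JD')/D'\big)\leq\e^{\eps k}.$$
After it, the following event $E_i$ holds for each $i$: the interior of $B_{D\rho}(u_i)$ contains a family of at most $Ck$ minus clusters of total size $v_i$. Here $v_i\leq Ck^\alpha$ and $\sum_iv_i\geq(t-C\eps^{1/d})k^\alpha$. The centers, the radii and the $v_i$ have polynomially many possible values, so we may fix them.

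\emph{Step 3: the Wulff bound.} Given $\omega$, the events $E_i$ are independent, and the probability of $E_i$ depends only on the edges of $B_{D\rho}(u_i)$. By Theorem \ref{thm:inputs}(1),
$$\PP\Big[\bigcap_iE_i\Big]\leq\prod_i2\,\PP_i[E_i],$$
where $\PP_i$ is the measure with wired and plus boundary conditions in $\Lambda_i=B_{2D\rho}(u_i)$.

On $E_i$, either $M_{\Lambda_i}\leq m^*|\Lambda_i|-2v_i+2\eps^2k^\alpha$, or flipping the family gives a magnetization larger than $m^*|\Lambda_i|+2\eps^2k^\alpha$. Flipping preserves probabilities, and each configuration has at most $\e^{O(k\log k)}$ preimages. By \eqref{eq:excess}, the second case has probability at most $\e^{-ck^\alpha}$.

Theorem \ref{thm:inputs}(4) applies to the first case because $D$ is large, and it does so uniformly in $v_i$ by monotonicity. We obtain
$$\PP_i[E_i]\leq\exp\big(-\gamma\,(v_i-\eps^2k^\alpha)_+^{1/\alpha}+o(k)\big).$$
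It remains to multiply these bounds, to use the subadditivity of $v\mapsto v^{1/\alpha}$, and to let $\eps\to0$.
\end{proof}

\section{Asymptotics of the cumulants}\label{sec:proof}

Set
$$\Theta=\max_{t>0}\,(\log t-\gamma t^{1/\alpha})=\alpha\log(\alpha/\gamma)-\alpha,\qquad T_k=\big(\e^{1+\Theta}k^{\alpha-1}\big)^k.$$
The maximum is attained at $t_*=(\alpha/\gamma)^\alpha$. Put $t_0=\e^{\Theta-1}<t_*$, and fix $\delta\in(0,1)$ with $c_1\delta^{1-\alpha}\geq3/t_0$. From now on, $k$ is large and
$$b=\delta k,\qquad b_0=\sqrt k,\qquad\text{so that}\quad r_b\geq3k^{1-\alpha}/t_0.$$
We consider cubes $\Lambda$ of side $\ell$ with $|\Lambda|\leq\e^b$, and all the terms $o(\cdot)$ are uniform over these cubes. A quantity is called \emph{negligible} if it is $O(\ell^C\e^{-ck}T_k)$.

\subsection{The residue}
Define $R$ for $|z|\leq r_b$ by
\begin{equation}\label{eq:residue}
\EE[\e^{zX}]=\e^{F_b(z)}\,(1+R(z)).
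\end{equation}
Let $\cA$ be a finite non-empty family of disjoint $4$-connected sets, each of size larger than $b$, and let $\|\cA\|$ be their total size. Run the exploration from $S_0=\bigcup_{K\in\cA}K^{+8}$, and call $\eta$ its output. We define a positive measure on the pairs $(\cA,\eta)$ by
$$\MM[g]=\sum_\cA\EE\big[g(\cA,\eta)\,;\ \text{each }K\in\cA\text{ is a defect with }q(K)\geq1\big].$$
This event is determined by $\eta$, and on it the members of $\cA$ are exposed. Expand the product in
$\e^{zX}=\e^{zX_b}\prod_{|K|>b}(1+(\e^{zq(K)}-1))$,
and condition each term on its own $\eta$. We get
$$R(z)=\MM[f(z)],\qquad f(z)=\e^{zN_b+G^\eta_b(z)}\prod_{K\in\cA}(\e^{zq(K)}-1).$$
The exchanges of sums and integrals are legitimate because $X\leq|\Lambda|$.

We attach three real numbers to $(\cA,\eta)$:
$$N=\sum_{K\in\cA}q(K)+N_b-N_{b_0},\qquad a=N_{b_0}+(G^\eta_{b_0})'(0),\qquad s=\|\cA\|+\frac{c_0}4|S|^{1/\alpha}.$$
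By Proposition \ref{prop:zero} and Schwarz's lemma,
\begin{equation}\label{eq:second}
zN_{b_0}+G^\eta_{b_0}(z)=az+O(|z|^2|S|/r_{b_0})\qquad(|z|\leq r_{b_0}).
\end{equation}
Set $\eps_k=C(\e^{-b_0}+r_b/r_{b_0})$, which tends to $0$. For $|z|\leq r_b$, we then have
\begin{equation}\label{eq:f}
f(z)=\e^{Nz+E(z)}\prod_{K\in\cA}(1-\e^{-zq(K)}),\qquad|E(z)|\leq(|a|+\eps_k|S|)\,|z|,
\end{equation}
with $E$ real on the real axis. In particular,
$$|f(z)|\leq\e^{\nu|z|},\qquad\text{where }\nu=N+|a|+\eps_k|S|\leq Cs^\alpha.$$

\begin{lemma}\label{lem:M}
One has $\MM[\e^s]\leq1/2$. Moreover, for fixed $s_0$ and uniformly for bounded $t\geq0$,
\begin{align}
\MM[\,s\leq s_0k,\ |a|>k^\alpha/\log k\,]&\leq\e^{-k\log k},\label{eq:Ma}\\
\MM[\,s\leq s_0k,\ \nu\geq tk^\alpha\,]&\leq\ell^C\exp\big(-k\max(\gamma t^{1/\alpha},\delta)+o(k)\big).\label{eq:Mnu}
\end{align}
\end{lemma}

\begin{proof}
For fixed $\cA$, Lemma \ref{lem:explore} gives $\EE\exp(\frac{c_0}2|S|^{1/\alpha})\leq C\e^{2\|\cA\|}$. A defect $K$ with $q(K)\geq1$ is such that $\widehat K$ contains a block meeting $\Lambda$, and we restrict the sum over $\cA$ accordingly. By the Cauchy--Schwarz inequality and \eqref{eq:peierls},
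$$\MM[\e^s]\leq C\sum_\cA\theta^{\|\cA\|/2}\e^{2\|\cA\|}\leq C\big(\exp(|\Lambda|\e^{-8b})-1\big)\leq\frac12.$$
Since $s>b$, the total mass of $\MM$ is at most $\e^{-\delta k}$.

If $s\leq s_0k$, then $|S|\leq Ck^\alpha$, the family $\cA$ has at most $s_0/\delta$ members, and there are $\e^{O(k)}$ possible families. Fix one of them. For real $z$, the exponential of the left-hand side of \eqref{eq:second} is $\EE^\eta[\e^{zX_{b_0}}]/\EE[\e^{zX_{b_0}}]$, which has mean $1$. Markov's inequality with $z=\pm c\,r_{b_0}/\log k$ gives
$$\PP[\,|S|\leq Ck^\alpha,\ |a|>k^\alpha/\log k\,]\leq2\exp\big(-c\,k^{(\alpha+1)/2}/\log^2k\big).$$
This proves \eqref{eq:Ma}.

Outside the event in \eqref{eq:Ma}, one has $\nu=N+o(k^\alpha)$. Given $U$, the family $\cA$ is determined by one site in each of its members, and there are at most $(\ell k)^C$ choices for these sites. Each $1$-connected component of $S$ contains one of them, so $S$ lies in their $Ck^\alpha$-neighborhood $F$. Then $N\leq|V|$ in the notation of Proposition \ref{prop:wulff}. That proposition and the bound on the total mass give \eqref{eq:Mnu}.
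\end{proof}

\subsection{Absence of cancellations}
For a large constant $s_0$, chosen in the proof below, set
$$I_k(\Lambda)=(\e/k)^k\,\MM[N^k\,;\ s\leq s_0k].$$

\begin{proposition}\label{prop:coeff}
One has $I_k(\Lambda)\leq\ell^C\e^{o(k)}T_k$. Up to negligible errors, both $[z^k]R$ and $\kappa^{(k)}(X)/k!$ are of the form $\e^{o(k)}I_k(\Lambda)$.
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{eq:Mnu} and the definition of $\Theta$. Since $R(0)=0$, Equation \eqref{eq:residue} gives
$$\frac{\kappa^{(k)}(X)}{k!}=[z^k]F_b+\sum_{j=1}^k\frac{(-1)^{j-1}}j\,\MM^{\otimes j}\big[[z^k]f_1\cdots f_j\big].$$
The first term is at most $C|\Lambda|r_b^{-k}$ in modulus, which is negligible. For the others, Cauchy's inequality on the circle of radius $k/\max(\sum_i\nu_i,t_0k^\alpha)$ gives
\begin{equation}\label{eq:cauchy}
\big|[z^k]f_1\cdots f_j\big|\leq(\e/k)^k\max\Big(\sum_i\nu_i,\ t_0k^\alpha\Big)^k.
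\end{equation}

\emph{Very large defects.} Suppose that $\sum_is_i=uk$ with $u>s_0$. Then $\sum_i\nu_i\leq Cu^\alpha k^\alpha$. Choose $s_0$ so that $Cu^\alpha\leq t_0\e^u$ for all $u>s_0$. The bound \eqref{eq:cauchy} is then at most $\e^{-k}T_k\prod_i\e^{s_i}$. As $\MM[\e^s]\leq1/2$, these terms contribute at most $\e^{-k}T_k$ in total. We may now assume that $\sum_is_i\leq s_0k$, and hence that $j\leq s_0/\delta$.

\emph{Nonlinear terms.} Let $j\geq2$. Write $\nu_i=t_ik^\alpha$ and $x_i=\max(\gamma t_i^{1/\alpha},\delta)$. The function $\sum_ix_i-(\sum_ix_i^\alpha)^{1/\alpha}$ is increasing in each variable, so
$$\sum_ix_i\geq\gamma\Big(\sum_it_i\Big)^{1/\alpha}+\delta',\qquad\delta'=\delta\,(2-2^{1/\alpha})\in(0,1).$$
It follows that $\log\max(\sum_it_i,t_0)-\sum_ix_i\leq\Theta-\delta'$. Divide the bounded range of each $t_i$ into intervals of length $1/k$. By \eqref{eq:Mnu} and \eqref{eq:cauchy}, these terms contribute at most $\ell^C\e^{-\delta'k+o(k)}T_k$, which is negligible.

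\emph{The linear term.} By \eqref{eq:Ma} and \eqref{eq:cauchy}, we may assume that $|a|\leq k^\alpha/\log k$, both here and in $I_k(\Lambda)$. Then $|E(z)|\leq o(k^\alpha)|z|$ in \eqref{eq:f}. Let $q_1,\ldots,q_n$ be the charges of the members of $\cA$, so that $n\leq s_0/\delta$. We have
$$[z^k]f=\int_{[0,q_1]\times\cdots\times[0,q_n]}[z^{k-n}]\,\e^{(N-u_1-\cdots-u_n)z+E(z)}\,du.$$
The domain has volume at most $k^C$, and it contains $[0,1]^n$. Set $N'=N-\sum_iu_i\in[0,N]$. If $N'\geq t_0k^\alpha$, Lemma \ref{lem:saddle} shows that the integrand is positive and equal to $\e^{o(k)}(\e N'/k)^k$. If $N'<t_0k^\alpha$, Cauchy's inequality bounds it by $\e^{-k+o(k)}T_k$. Therefore
$$[z^k]f=\e^{o(k)}(\e N/k)^k+O(\e^{-k/2}T_k).$$
Integrating against the positive measure $\MM$ ends the proof.
\end{proof}

\begin{lemma}\label{lem:lower}
If $\ell\geq k^3$, then $I_k(\Lambda)\geq\ell^d\,\e^{-o(k)}\,T_k$.
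\end{lemma}

\begin{proof}
Consider first a cube $\Lambda_0$ of side $\lceil Dk^{1/(d-1)}\rceil$, where $D$ is fixed and $t_*<m^*v_0D^d$. By Proposition \ref{prop:zero} and Schwarz's lemma, $F_b(z)=z\,\EE X_{b_0}+O(\eps_k|z||\Lambda_0|)$. By \eqref{eq:peierls}, $\EE X-\EE X_{b_0}=o(|\Lambda_0|)$. So, for this cube,
$$1+R(z)=\EE\big[\e^{(X-\EE X)z+E(z)}\big],\qquad|E(z)|\leq o(k^\alpha)|z|,$$
with $E$ deterministic and real on the real axis. We take the $k$-th coefficient inside the expectation.

By Cauchy's inequality, the event $|X-\EE X|\leq t_0k^\alpha$ contributes $O(\e^{-k/2}T_k)$. By Cauchy's inequality and \eqref{eq:excess}, so does the event $X-\EE X<-t_0k^\alpha$. On the remaining event, Lemma \ref{lem:saddle} applies. Since $\mu^+_{\Lambda_0}$ dominates $\mu^+$, Theorem \ref{thm:inputs}(4) gives
$$\PP[X-\EE X\geq t_*k^\alpha]\geq\exp(-\gamma t_*^{1/\alpha}k-o(k)).$$
Thus $[z^k]R\geq\e^{-o(k)}T_k$, and Proposition \ref{prop:coeff} yields $I_k(\Lambda_0)\geq\e^{-o(k)}T_k$.

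The cube $\Lambda$ contains at least $\ell^dk^{-3d}$ translates of $\Lambda_0$ by vectors of $L\Z^d$, at mutual distances at least $k^2$. A defect of size at most $s_0k$ can have a non-zero charge in at most one of them. The exploration and the quantity $s$ do not depend on the cube, and the charges increase with the cube. Hence $I_k(\Lambda)\geq\ell^dk^{-3d}I_k(\Lambda_0)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}
Since $M_\Lambda=|\Lambda|-2X$, Lemma \ref{lem:poly} shows that the polynomial
$$\widetilde P_k(\ell)=\frac{P_k(\ell)}{(-2)^k\,k!}$$
differs from $\kappa^{(k)}(X)/k!$ by at most $1$ when $\ell\geq k^3$. By Proposition \ref{prop:coeff}, it is at most $\e^{o(k)}T_k$ in modulus at the points $\ell=k^3,2k^3,\ldots,(d+1)k^3$. By Lagrange interpolation, all its coefficients satisfy the same bound.

Now take $\ell=\lfloor\e^{\eps k}\rfloor$, where $\eps>0$ is fixed and so small that $|\Lambda|\leq\e^b$ and that the negligible errors are $O(\e^{-ck}T_k)$. Proposition \ref{prop:coeff} and Lemma \ref{lem:lower} give
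$$\widetilde P_k(\ell)\geq\ell^d\,\e^{-o(k)}\,T_k,$$
whereas the terms of degree less than $d$ contribute at most $\ell^{d-1}\e^{o(k)}T_k$. So the coefficient of degree $d$ is positive, and it is equal to $\e^{o(k)}T_k$. By Stirling's formula,
$$\Psi^{(k)}(0+)=(-2)^k\,k!\,T_k\,\e^{o(k)}=(-1)^k\,(k!)^\alpha\,\big(2(\alpha/\gamma)^\alpha\big)^k\,\e^{o(k)}.$$
Since $\gamma^\alpha=w^\alpha/m^*$, this is the announced formula. \qed

\end{document}
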